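# Generally convergent rational algorithms exist in every dimension greater than one

Claude

*Autonomous unpublished manuscript*

**Abstract.** McMullen proved that no rational iteration in one complex variable finds a root of a generic polynomial of degree at least four from a generic starting point. We show that this obstruction is confined to dimension one. For every $n\ge2$ and all degrees, there is a rational iteration on $\mathbb C^n$ that solves almost every system of $n$ polynomial equations from almost every starting point. The solutions are superattracting fixed points. Newton's method is not such an iteration, even for two quadratic equations.

## 1. Introduction

Hubbard and Papadopol [HP] and Roeder [R] began the global study of the basins of Newton's method in two complex variables. Two questions lie behind that study. Do the basins of the roots fill the space? If not, can the basins of some other rational iteration do so? We answer both.

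A *problem* consists of an irreducible complex variety $V$ of inputs and a closed subvariety $Z\subset V\times\mathbb C^n$ whose generic fibre $Z_v$ is finite and nonempty. In the main example, $V$ is the space of systems of degrees $d_1,\dots,d_n$ and $Z_v$ is the solution set.

A *purely iterative algorithm* is a rational map $T:V\times\mathbb C^n\dashrightarrow\mathbb C^n$. Following Smale [Sm], it is *generally convergent* if the iterates $T_v^k(x)$ converge to a point of $Z_v$ for all $(v,x)$ in an open set of full measure. Such a set is dense, so this implies general convergence in the sense of [M, DM].

### Previous results

Smale asked whether generally convergent algorithms exist.

- For $n=1$, McMullen [M] proved that they exist exactly in degrees at most 3. Doyle and McMullen [DM] proved that finite towers of them solve the quintic but not the sextic.
- General convergence becomes possible if one allows complex conjugation (Shub and Smale [SS]) or fresh random choices at each step (Sumi [Su]).
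- Rational maps with finite symmetry groups solve particular equations, such as the sextic in two dimensions (Crass [C2]). The known symmetric families for arbitrary degree have dimension growing with the degree [C1, U].
- The two standard multivariable root finders are not generally convergent. This was proved for the Weierstrass method by Reinke, Schleicher and Stoll [RSS], and for the Ehrlich–Aberth method by Grabbel, Srkalovic and Schleicher [GSS].

In [RSS, §2] the authors ask whether an analogue of McMullen's theorem holds in several variables.

### New results

**Theorem 1.** *Every problem with $n\ge2$ has a generally convergent purely iterative algorithm $T$. For $v$ in a nonempty Zariski-open set, $T_v$ is holomorphic at each point of $Z_v$, fixes it, and has zero derivative there. For systems of prescribed degrees, $T$ can be defined over $\mathbb Q$.*

Combined with [M], this settles Smale's question for systems: **a generally convergent algorithm exists if and only if $n\ge2$ or $d_1\le3$.**

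Theorem 1 comes from one explicit map. Let $p$ be monic with simple roots. Let $q$ be the polynomial of degree less than $\deg p$ with $qp'\equiv1\pmod p$. Put
$$N(z)=z-p(z)q(z),\qquad L(z)=1-2/z^2 .$$
Define $T_p(z,w)=(\hat z,\hat w)$ by
$$\hat z=\frac{(z^2-1)N(z)+w^{48}p(z)^{51}L(z)}{(z^2-1)+w^{48}p(z)^{51}},\qquad \hat w=\bigl(w+p(z)\bigr)\frac{p(\hat z)}{p(z)}. \tag{1}$$

**Theorem 2.** *In every degree, the orbit of $(z,w)$ under $T_p$ converges to a point $(r,0)$ with $p(r)=0$, for all $(p,z,w)$ in an open set of full measure. If $r\notin\{0,\pm1\}$, then $(r,0)$ is a fixed point of $T_p$ with zero derivative.*

With one more variable, the exceptional inputs lie in a proper subvariety.

**Theorem 3.** *Every problem with $n\ge3$ has a purely iterative algorithm that, for every $v$ in a nonempty Zariski-open set, converges to a point of $Z_v$ from an open set of starting points of full measure.*

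In Theorem 3 the solutions may be points of indeterminacy, and the iteration stops if it lands on one. Take $Z=\{(p,x):p(z)=\prod(z-x_i)\}$. We obtain, for every $d\ge3$, an iteration on $\mathbb C^d$ that finds all roots at once and is generally convergent in the stricter sense of [RSS, GSS].

For Newton's method the answer is negative.

**Theorem 4.** *Newton's method has an attracting 3-cycle for a nonempty open set of systems of two quadratic equations. It is generally convergent for degrees $d_1,\dots,d_n$ if and only if $d_1\cdots d_n\le2$.*

Theorems 1–3 are existence results, and we make no claim of efficiency. Like Newton maps in several variables, our maps have points of indeterminacy.

### The idea

Like the maps in [R], $T_p$ is a rational skew product. The quantity $s=w/p(z)$ increases by 1 at each step and acts as a clock. At time $k$, the map in $z$ is close to the chaotic Lattès map $L$ except near the roots. Around each root is a trap of area comparable to $k^{-48/49}$. These areas have divergent sum, so a chaotic orbit should fall into a trap.

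The difficulty is that the traps create new critical points, which could produce spurious attractors or wandering domains. We control them for almost every translate of $p$. The method adapts the parameter exclusion and binding arguments of Benedicks and Carleson [BC], but uses none of their results.

## 2. Reduction to one variable

Fix a monic polynomial $p_0$ with simple roots and $s\in\mathbb C\setminus\{0,-1,-2,\dots\}$. For $t\in\mathbb C$, put $p(z)=p_0(z-t)$ and
$$f_k=f_{k,t}=\frac{N+A_kL}{1+A_k},\qquad A_k(z)=\frac{(s+k)^{48}p(z)^{99}}{z^2-1}.$$

**Proposition 5.** *For almost every $t$ and almost every $z_0$, the sequence $z_{k+1}=f_k(z_k)$ converges at least geometrically to a root of $p$.*

Sections 3–6 prove this. We first deduce Theorems 1–3.

*Proof of Theorem 2.* At a root $r$ we have $N(r)=r$ and $N'(r)=0$. If $r\notin\{0,\pm1\}$, then $\hat z-r$ is holomorphic near $(r,0)$ and divisible by $(z-r)^2$. Hence $p(\hat z)/p(z)$ is holomorphic and divisible by $z-r$. This proves the local statement. The formulas are also holomorphic in $p$, so the set of $(p,z,w)$ attracted to such fixed points is open.

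In the birational coordinates $(z,s)$, with $s=w/p(z)$, the orbit is $(z_k,s+k)$. If $p(0)\ne0$, each $f_k$ is nonconstant, since it has an isolated pole at $0$. So for fixed $p$ and $s$, only countably many $z_0$ lead to a zero of a denominator in (1). When $z_k\to r$ geometrically, $w_k=(s+k)p(z_k)\to0$. Proposition 5 and Fubini's theorem finish the proof. ∎

*Proof of Theorem 1.* Choose linear coordinates in which $x_1$ separates the points of the generic fibre. By Lagrange interpolation, on a Zariski-open subset of $V$,
$$Z_v=\{x:\ p_v(x_1)=0,\ \ x_i=g_{i,v}(x_1)\ \ (i\ge2)\}.$$
Here $p_v$ has simple roots, and the polynomials $p_v,g_{i,v}$ depend rationally on $v$.

Put $p=p_v(\,\cdot-t)$, and use the coordinates $z=x_1+t$ and $y_i=x_i-g_{i,v}(x_1)$. Apply (1) to $(z,y_2)$, and set $\hat y_i=y_i\,p(\hat z)/p(z)$ for $i\ge3$. These ratios $y_i/p(z)$ are constant along orbits. As above, the solutions are fixed with zero derivative, and the convergence set is open and of full measure in $(v,t,x)$. By Fubini, almost every constant $t$ works.

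The space of all systems of given degrees is invariant under linear changes and translations of $x$. In that case the original coordinate $x_1$ and the value $t=0$ work, and everything is defined over $\mathbb Q$. ∎

*Proof of Theorem 3.* Let $z=x_1$ and take $y_i$ as above. Read both parameters from the state:
$$s=y_2/p_v(z),\qquad t=y_3/p_v(z).$$
With $p_0=p_v$, set $\hat z=f_{0,t}(z+t)-t$. Set $\hat y_2=(s+1)p_v(\hat z)$, and $\hat y_i=y_i\,p_v(\hat z)/p_v(z)$ for $i\ge3$. Then $t$ is constant along orbits. For each $v$, Proposition 5 gives convergence from almost every starting point. Its proof shows that almost every orbit enters a trap of Lemma 6(a). That estimate is locally uniform in $(s,t)$, so entering a trap is an open condition. ∎

## 3. The maps $f_k$

### The flat metric

The critical points of $L$ are $0$ and $\infty$, and $0\mapsto\infty\mapsto1\mapsto-1\mapsto-1$. Put $P=\{\infty,1,-1\}$. The metric $|dz|/|z^2-1|^{3/4}$ is flat, with cone angles $\pi,\pi/2,\pi/2$ at the points of $P$. Direct computation shows that $L$ multiplies lengths by $\lambda=\sqrt2$.

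Distances, balls $B(x,R)$ and derivative norms $\|f'\|$ refer to this metric. It is comparable to the spherical metric away from $P$, and dominates a multiple of it everywhere. Areas on the sphere are spherical areas.

The letters $c,C$ denote positive constants that may change from line to line, and $a\asymp b$ means $ca\le b\le Ca$. Times $i,j,k$ are assumed sufficiently large unless stated otherwise.

### Traps and critical points

Let $\mathcal R$ be the set of roots of $p$. Only finitely many $t$ make $\mathcal R$ meet $\{0,\pm1\}\cup L(\mathcal R)$. It suffices to treat $t$ in a disc $\Omega$ whose closure avoids these values.

Put $\rho_k=k^{-0.48}$. For $r\in\mathcal R$, define $u_k(r)>0$ by
$$\frac{|r-L(r)|\,|p'(r)|^{99}}{|r^2-1|}\,k^{48}u_k(r)^{98}=\frac12 .$$
Thus $u_k(r)\asymp k^{-24/49}=o(\rho_k)$. For a large constant $K$, define the *trap*, the *inner disc* and the *annulus*:
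$$U_k(r)=\{|z-r|<u_k(r)\},\qquad I_k(r)=\{|z-r|<\rho_k/K\},$$
$$H_k(r)=\{\rho_k/K\le|z-r|\le K\rho_k\}.$$
Omitting $r$ means taking the union over all roots.

**Lemma 6.** *For suitable $K$ and $\kappa\in(0,1)$, the following hold uniformly in $t\in\Omega$. The map $f_k$ depends holomorphically on $t$ and has the same values and local degrees as $L$ on $P\cup\{0\}$.*

*(a) On $U_k(r)$ we have $|f_k(z)-r|\le0.6|z-r|$. Hence $f_k(U_k(r))\subset\{|z-r|<0.7u_{k+1}(r)\}$.*

*(b) Outside $U_k\cup H_k$ we have $\|f_k'\|\ge1.4$. If $\operatorname{dist}(z,\mathcal R)\ge k^{-1/5}$, then*
$$\|f_k'(z)\|=\lambda+O(1/k),\qquad \operatorname{dist}(f_k(z),L(z))\le k^{-2}.$$

*(c) The critical points outside $U_k$ are $0$, $\infty$, and a set $\Sigma_k$ consisting of 100 simple critical points in each $H_k(r)$. The $\kappa\rho_k$-neighbourhood of $\Sigma_k$ lies in $H_k$. Put*
$$\delta_k(z)=\min\{1,\ \operatorname{dist}(z,\Sigma_k)/(\kappa\rho_k)\}.$$
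*For $z\in H_k(r)$ we have $\|f_k'(z)\|\asymp\delta_k(z)$, and*
$$\operatorname{dist}(f_k(z),L(r))\le C\rho_k,\qquad \operatorname{dist}(f_k(z),f_k(\Sigma_k))\le C\rho_k\delta_k(z)^2 .$$

*(d) If $z\in I_k(r)$, $f_k(z)\in I_{k+1}(r)$ and $|z-r|\ge1.05u_k(r)$, then $|f_k(z)-r|\ge2|z-r|$.*

*Proof.* Drop the index $k$. Put $S=(s+k)^{48}$ and $h=N-L$, so that
$$f=L+\frac h{1+A}=N-\frac{hA}{1+A}.$$
Fix small disjoint *root discs* about the roots, on which $h$ is bounded away from $0$. Take them small enough that they and their $L$-images stay away from $P$.

Outside the root discs, $f$ is a holomorphic family in $(t,1/S)$, equal to $L$ at $1/S=0$. Its values and local degrees on $P\cup\{0\}$ are those of $L$. Hence $(f')^4(z^2-1)^3/(f^2-1)^3$ is holomorphic there and equals $-4+O(1/S)$. Its modulus is $\|f'\|^4$. Flat distance is at most a constant times the fourth root of spherical distance, so (b) holds in this region. By Hurwitz's theorem, the only critical points there are $0$ and $\infty$.

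In a root disc, $f$ is a holomorphic map of $(z,t)$ to the sphere, because $h\ne0$. Put $\zeta=z-r$. Then
$$|A/\zeta|\asymp(|\zeta|/u)^{98},\qquad |A\zeta|\asymp(|\zeta|/\rho)^{100}.$$
We treat four zones.

*Outer zone, $|\zeta|\ge K\rho$.* Here $f-L$ and $f'-L'$ are $O((\rho/|\zeta|)^{100})$. This gives (b) for large $K$.

*Annulus.* As $k\to\infty$,
$$\frac{f(r+\rho v)-L(r)}{\rho}\longrightarrow L'(r)v+\frac{h(r)(r^2-1)}{p'(r)^{99}}\,v^{-99}$$
locally uniformly on $\mathbb C^*$. The limit has 100 simple critical points on a circle. This gives the statements of (c) about $H_k$.

*Middle zone, $Ku\le|\zeta|\le\rho/K$.* Differentiating gives
$$f'=\frac{A}{(1+A)^2}\Bigl(L'A-\frac{99h(r)}\zeta+\frac{N'}A+O(1)\Bigr).$$
Here $N'/A=O(1)$, so for large $K$ the second term in the bracket dominates. Also $1+|f|^2\le C(1+|A|)^2/|1+A|^2$. The spherical derivative is therefore at least
$$c\min\{|A/\zeta|,\ |A\zeta|^{-1}\}\ge cK^{98},$$
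with $c$ independent of $K$. This gives (b).

*Inner zone, $|\zeta|\le Ku$.* Whenever $\zeta$ and $A$ are $o(1)$, as they are here,
$$|f(z)-r|=\Bigl(\bigl(\tfrac12+o(1)\bigr)(|\zeta|/u)^{98}+o(1)\Bigr)|\zeta|. \tag{2}$$
This proves (a). For $u\le|\zeta|\le Ku$, differentiation likewise gives $|f'|=(\frac{99}2+o(1))(|\zeta|/u)^{98}$. Both $z$ and $f(z)$ tend to $r$, so (b) holds.

These estimates exclude any further critical points outside the traps. Finally, the hypotheses of (d) force $A=o(1)$, so (d) also follows from (2). ∎

**Lemma 7.** *Fix $t_0\in\Omega$. For $t$ near $t_0$ and any $z$, there is $z'$ with*
$$\operatorname{dist}(z,z')\le C|t-t_0|,\qquad \operatorname{dist}(f_{k,t}(z),f_{k,t_0}(z'))\le C|t-t_0| .$$
*The constant and the neighbourhood of $t_0$ are independent of $k$.*

*Proof.* The operator $\partial_t+\partial_z$ sends $p$ to $0$ and $N$ to $1$. In the root discs it therefore sends $A$ to $O(A)$, and
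$$|(\partial_t+\partial_z)f|\le C(1+|1+A|^{-2})\le C(1+|f|^2).$$
Let $\psi$ be a smooth cutoff supported in the root discs and equal to 1 near the roots. Then $Y=\partial_tf+\psi\,\partial_zf$ has bounded spherical norm everywhere.

Let $\chi$ be a smooth cutoff equal to 1 near $P$, with small support. Consider the vector field
$$\xi=\psi-\chi(f)\,Y/\partial_zf .$$
If $\chi(f(z))\ne0$, there are two possibilities. Either $z$ is in a middle zone, where the spherical derivative is large. Or $z$ is near $P\cup\{0\}$, where $\psi=0$. There $\partial_tf/\partial_zf$ is a bounded holomorphic vector field vanishing on $P$, because the values and local degrees of $f$ on $P\cup\{0\}$ do not depend on $t$.

Thus $\xi$ is smooth and has bounded flat norm. The derivative $\partial_tf+\xi\,\partial_zf=(1-\chi(f))Y$ also has bounded flat norm. Now solve $dz=\xi\,dt$ along the segment from $t$ to $t_0$. ∎

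**Lemma 8.** *Almost every $t\in\Omega$ has the following property.*

**(D)** *No $L$-orbit of a root meets $P$, and there is $c>0$ with $\operatorname{dist}(L^n(r),\mathcal R)\ge c/n$ for all $r\in\mathcal R$ and $n\ge1$.*

*Proof.* The flat sphere is $\mathbb C/\Gamma$ for a crystallographic group $\Gamma$, and $L$ lifts to a similarity $\tilde L$ of ratio $\lambda$. Locally in $t$, two roots $r,r'$ lift to bi-Lipschitz holomorphic functions $a(t),b(t)$. The inequality $\operatorname{dist}(L^n(r),r')<1/n$ means that $|\tilde L^na(t)-\gamma b(t)|<1/n$ for some $\gamma\in\Gamma$.

Only $O(2^n)$ elements $\gamma$ can occur. For large $n$, each contributes a parameter set of area $O(2^{-n}n^{-2})$. Apply Borel–Cantelli. Finally, discard the countably many $t$ with $L^n(r)\in\mathcal R\cup P$ for some $r$ and $n\ge1$. ∎

## 4. Derivatives and pullbacks

Fix $t$ satisfying (D). Constants, and the meaning of "sufficiently large", may now depend on $t$.

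Write $F_{i,j}=f_{j-1}\circ\dots\circ f_i$. For an orbit segment $z_k,\dots,z_j$, put
$$D(i,j)=\|F_{i,j}'(z_i)\|,\qquad \delta_i=\delta_i(z_i).$$
We use three terms:

- The segment is *live* if $z_i\notin U_i$ for $k\le i<j$.
- A time $i$ is a *pass* if $z_i\in H_i$. At all other times $\delta_i=1$.
- The segment *ends near a root* if $\operatorname{dist}(z_j,\mathcal R)\le(\log j)^{-2}$.

Let $n_i$ be the largest integer with $\lambda^{n_i}\rho_i\le(\log i)^{-2}$. Then $n_i\asymp\log i$ and $\lambda^{n_i}=i^{0.48+o(1)}$.

**Lemma 9.** *Suppose a live segment ends near a root at time $j$.*

*(a) If $i<j$ is a pass, then $j>i+n_i$.*

*(b) If $\delta_l\ge l^{-0.07}$ for $i\le l<j$, then $D(i,j)\ge1.3^{j-i}$.*

*(c) If $i<j$ is a pass and $\delta_l\ge l^{-0.07}$ for $i<l<j$, then*
$$D(i+1,j)\ge\frac c{\rho_i\log^2i},\qquad \rho_i\delta_iD(i,j)\ge\frac{c\,\delta_i^2}{\log^2i}.$$

*Proof.* Let $z_i\in H_i(r)$. Lemma 6(b,c) and (D) give, by induction on $1\le n\le n_i$,
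$$\operatorname{dist}(z_{i+n},L^n(r))\le C\lambda^n\rho_i,\qquad \operatorname{dist}(z_{i+n},\mathcal R)\ge c/\log i .$$
This proves (a). It also shows that these $n_i$ steps have total derivative $\asymp\lambda^{n_i}$.

If $\delta_i\ge i^{-0.07}$, the pass and these steps together have derivative at least
$$c\,i^{-0.07}\lambda^{n_i}=\lambda^{(41/48-o(1))n_i}\ge1.3^{n_i+1}.$$
Every step outside such blocks expands by at least $1.4$. This proves (b). For (c), apply (b) from time $i+n_i+1$. ∎

A *standard ball* is a ball $B(x,R)$ of small radius with either $x\in P$ or $\operatorname{dist}(x,P)\ge2R$.

We use Koebe's theorem in the following form. Let $g$ be a univalent inverse branch of some $F_{i,j}$ on a standard ball with $x\notin P$. Since $P$ is forward invariant, $g$ omits $P$. Thus $|g'|$, $|g-1|$ and $|g+1|$ each vary by a bounded factor on $B(x,3R/4)$. So $g$ has uniformly bounded distortion there, in both the flat and spherical metrics. Moreover, for $y\in B(x,R/2)$ and $\varepsilon\le cR\|g'(y)\|$,
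$$B(g(y),\varepsilon)\subset g\bigl(B(y,\,C\varepsilon/\|g'(y)\|)\bigr). \tag{3}$$

Let $z_k,\dots,z_j$ end in a standard ball $B=B(x,R)$. Let $W_i$ be the component of $F_{i,j}^{-1}(B)$ containing $z_i$. Call this pullback *regular* if $W_i$ misses $U_i\cup\Sigma_i$ for $k\le i<j$. In that case $F_{k,j}:W_k\to B$ is univalent if $x\notin P$. If $x\in P$, it is branched only over $x$ and has degree at most 4.

A path in $B$ starting at $z_j$ lifts to paths starting at the points $z_i$. The endpoints $z_i'$ of these lifts form an orbit. Call it a *companion* if the path has length at most $2R$ and $\delta_i'\ge\delta_i/2$ for $k\le i<j$. Primes on $\delta$ and $D$ refer to the companion.

**Lemma 10.** *Suppose that $W_{j-1}\cap U_{j-1}=\emptyset$. Suppose also that every companion satisfies*
$$\rho_i\delta_i'D'(i,j)\ge4R/\kappa \tag{4}$$
*at each of its passes $i<j$. Then the pullback is regular.*

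*The first hypothesis holds in either of these cases:*

*(i) $B$ misses all the discs $\{|z-r|<0.7u_j(r)\}$;*

*(ii) $B=B(r,R)$ for a root $r$, with $R\le(\log j)^{-2}$ and $z_{j-1}\notin I_{j-1}(r)$.*

*Proof.* Traps map into traps, so no $W_i$ with $i<j$ meets $U_i$. In particular, companions are live.

Lift a unit-speed path of length at most $2R$. As long as the lifted orbit is a companion, (4) bounds the rate of change of each $\log\delta_i'$ by $1/(4R)$. The total change is at most $1/2<\log2$. By continuity, the lifted orbit remains a companion and never meets any $\Sigma_i$.

Apply this to the paths that run from $z_j$ to $x$ and then outwards along a radius. Let $\tilde x\in W_k$ be the lift of $x$. As $R'<R$ increases, consider the component of $F_{k,j}^{-1}(B(x,R'))$ containing $\tilde x$. It is filled by radial lifts until a critical point first appears on its boundary. That point would be the end of a radial lift. It would not lie over $P$, so its orbit would meet some $\Sigma_i$, which is impossible. Thus the radial lifts fill $W_k$, and the pullback is regular.

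Case (i) follows from Lemma 6(a). In case (ii), the traps of the other roots map outside $B$. So does $H_{j-1}(r)$, which separates $z_{j-1}$ from $U_{j-1}(r)$. ∎

A *critical orbit born at time $k$* is an orbit with $z_k\in\Sigma_k$. Section 5 establishes the following conditions for almost every $t$. Each is required of all critical orbits born at all sufficiently large times $k$.

**(A)** $\delta_j\ge k^{-0.03}$ for $k<j\le k+\log^2k$.

**(B)** $\delta_j\ge j^{-3}$ for all $j>k$.

Call a segment $z_k,\dots,z_j$ *tame* if it is live and $\delta_i\ge i^{-5}$ for $k\le i<j$.

**Lemma 11.** *Assume (D) and (A), and let $z_k,\dots,z_j$ be tame.*

*(a) If $\operatorname{dist}(z_j,\Sigma_j)\le\rho_jj^{-0.04}$, then $D(i,j)\ge1.1^{j-i}$ for $k\le i\le j$. Moreover, every pass $i<j$ satisfies*
$$\rho_i\delta_iD(i,j)\ge c\rho_jj^{-0.03}.$$

*(b) In all cases, $D(i,j)\ge j^{-6}1.1^{j-i}$.*

*Proof.* Call a time $i$ *deep* if $\delta_i<i^{-0.06}$.

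(a) Count $j$ as deep as well. Let $i<i'$ be consecutive deep times, and put $\Lambda=D(i+1,i')$. Lemma 9 gives
$$\Lambda\ge1.3^{i'-i-1},\qquad \Lambda\ge i^{0.47}.$$
We claim that
$$\delta_i^2\Lambda\ge c\,i^{-0.03}. \tag{5}$$
If $i'-i>\log^2i$, this follows from $\Lambda\ge i^{10}$ and tameness.

Otherwise put $R=\frac12\kappa\rho_{i'}i^{-0.03}$. By Lemmas 9(c) and 10, the ball $B(z_{i'},R)$ pulls back univalently to time $i+1$. By (A), no critical orbit born at time $i$ lies in this ball at time $i'$. So the pullback omits $f_i(\Sigma_i)$. Now (3) and Lemma 6(c) give $cR/\Lambda\le C\rho_i\delta_i^2$. Since $\rho_{i'}\asymp\rho_i$, this is (5).

It follows that
$$D(i,i')\ge c\delta_i\Lambda\ge c\,i^{-0.015}\Lambda^{1/2}\ge\Lambda^{0.45}\ge1.1^{i'-i},$$
and that $\rho_i\delta_iD(i,i')\ge c\rho_ii^{-0.03}$. From a time that is not deep, use Lemma 9(b,c) up to the next deep time. Multiplying these estimates proves (a).

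(b) Cut the segment at its last deep pass and at its last pass before $j$, when these exist. The steps at these passes contribute at least $cj^{-5.06}$ together. The remaining pieces are controlled, in order, by (a), Lemma 9(b) and Lemma 6(b). ∎

Lemmas 10 and 11(a) have the following consequence, under (D) and (A).

**(U)** *Suppose a live segment has $\delta_i\ge i^{-4}$ for $i<j$ and ends in $B(x,\rho_jj^{-0.04})$, with $x\in\Sigma_j$. Then this ball pulls back univalently along the segment.*

## 5. Parameter exclusion

The points of $\Sigma_k$ are holomorphic functions on $\Omega$. A critical orbit born at time $k$ therefore consists of meromorphic functions $z_i(t)$. At a fixed parameter satisfying (D), put $\Lambda_i=D(k+1,i)$. We need the bound
$$\Lambda_i\ge c\,1.05^{\,i-k}\qquad(k<i\le j). \tag{6}$$
It holds for a live critical orbit in each of two situations.

1. Suppose $j\le k+\log^2k$ and $\delta_l\ge k^{-0.03}$ for $k<l<j$. If there is no pass strictly between $k$ and $i$, use Lemma 6(b). Otherwise $i-k>n_k$, and cutting at the last pass gives $\Lambda_i\ge ck^{-0.03}1.3^{i-k}$. This implies (6).

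2. Suppose (A) holds and $z_{k+1},\dots,z_j$ is tame. Use the first situation for $i-k\le\log^2k$, and Lemma 11(b) for larger $i$.

The next lemma transfers univalence from the $z$-plane to the parameter plane.

**Lemma 12.** *Let $t_0$ satisfy (D). Consider a critical orbit born at time $k$ and a time $j>k$. Let $x(t)$ be a root or a point of $\Sigma_j$. Assume that, at $t_0$:*

- *the orbit satisfies (6);*
- *a ball $B(x,R)$ containing $z_j$, with $R\le\frac12(\log j)^{-2}$, has a regular pullback to time $k+1$.*

*Put $\varepsilon=\operatorname{dist}(z_j,x)$ and $\Lambda=\Lambda_j$. If $\varepsilon/R$ is sufficiently small, then $\varphi(t)=z_j(t)-x(t)$ has exactly one zero $a$ in the disc $|t-t_0|<cR/\Lambda$. It satisfies $|a-t_0|\le C\varepsilon/\Lambda$.*

*Proof.* Let $g_i:B(x,R)\to W_i$ be the inverse branches at the parameter $t_0$. On $B(x,3R/4)$ we have $\|g_i'\|\asymp\Lambda_i/\Lambda$. Put $\tau=t-t_0$, and assume $|\tau|\le cR/\Lambda$ with $c$ small.

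Fix a large integer $n$. For large $k$, Lemma 9(a) gives $k+n<j$. As $k\to\infty$, the function $z_{k+n}(t)$ converges uniformly near $t_0$ to $L^n(r(t))$, where $r$ is the root near which the orbit was born. The derivative of this limit has flat norm $\asymp\lambda^n\asymp\Lambda_{k+n}$. By (3), the function
$$\Psi(t)=g_{k+n}^{-1}(z_{k+n}(t))-z_j(t_0)$$
is defined and holomorphic on our disc, and $|\Psi(t)|\asymp\Lambda|\tau|$. The constants are independent of $n$, once $k$ is large in terms of $n$.

Put $y_i=g_i^{-1}(z_i(t))$. Lemma 7 and (3) give, inductively for $k+n\le i<j$,
$$|y_{i+1}-y_i|\le C\Lambda|\tau|\,(\Lambda_i^{-1}+\Lambda_{i+1}^{-1}).$$
By (6), these errors sum to at most $C\,1.05^{-n}\Lambda|\tau|$. In particular, all $y_i$ stay in $B(x,R/2)$, which justifies the induction.

Also $|x(t)-x(t_0)|\le C|\tau|$ by Cauchy's estimate, and $\Lambda\to\infty$ as $k\to\infty$. Since $y_j=z_j(t)$, we can fix $n$ so large that
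$$|\varphi(t)-\varphi(t_0)-\Psi(t)|\le\tfrac13|\Psi(t)| .$$
Apply Rouché's theorem on the circles $|\tau|=cR/\Lambda$ and $|\tau|=C\varepsilon/\Lambda$. If $\varepsilon=0$, then $a=t_0$. ∎

**Lemma 13.** *Almost every $t\in\Omega$ satisfies (A) and (B).*

*Proof.* Let $O\subset\Omega$ be open and let $\varphi$ be meromorphic. For an isolated zero $a\in O$, let $e(a)$ be the Euclidean distance from $a$ to the union of the other zeros and $\mathbb C\setminus O$. For $0<\theta<1$, put
$$O[\varphi,\theta]=\bigcup_a\{|t-a|<\theta e(a)\}.$$
The discs of radius $e(a)/2$ are disjoint and lie in $O$. Hence
$$\operatorname{area}O[\varphi,\theta]\le4\theta^2\operatorname{area}O. \tag{7}$$

For each pair $k<j$ there are boundedly many functions $\varphi=z_j-x$ as in Lemma 12. Taking unions over these functions as well, define
$$E_k=\bigcup_{k<j\le k+\log^2k}\Omega[\varphi,\rho_k\log^4k],$$
$$E_k'=\bigcup_{k<j\le k+\log^2k}E_k[\varphi,k^{-0.025}],\qquad E_k''=\bigcup_{j>k}\Omega[\varphi,j^{-2}].$$
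By (7), their areas are respectively
$$O(k^{-0.96}\log^{10}k),\qquad O(k^{-1.01}\log^{12}k),\qquad O(k^{-3}).$$
The last two bounds are summable. So almost every $t_0$ satisfies (D) and lies in only finitely many of the sets $E_k'\cup E_k''$. Fix such a $t_0$.

*Proof of (A).* Suppose (A) fails for a critical orbit born at a large time $k$. Let $j$ be the first time of failure. Let $j_0\in(k,j]$ be the first time at which $z_{j_0}\in I_{j_0}\cup H_{j_0}$, and let $r$ be the nearby root. The orbit is live up to time $j$ and satisfies (6).

The ball $B(r,(\log k)^{-3})$ pulls back regularly from time $j_0$ to time $k+1$. Indeed, case (ii) of Lemma 10 applies, and companions have $\delta_i'\ge1/2$, so Lemma 9(c) gives (4). Lemma 12 yields a zero $a$ with
$$|a-t_0|\le C\rho_k/\Lambda_{j_0},\qquad e(a)\ge c/(\Lambda_{j_0}\log^3k).$$
Consequently
$$\{|t-t_0|<\rho_k/\Lambda_{j_0}\}\subset E_k. \tag{8}$$

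Next let $x\in\Sigma_j$ be nearest to $z_j$. By Lemmas 9(c) and 10, the ball $B(x,\kappa\rho_j)$ pulls back regularly to time $k+1$. Lemma 12 gives a zero $a'$ of $z_j-x$ with
$$|a'-t_0|\le C\rho_kk^{-0.03}/\Lambda_j,$$
and no other zero within $c\rho_k/\Lambda_j$ of $t_0$. Lemma 9(b) gives $\Lambda_j\ge\Lambda_{j_0}$. By (8), we therefore have $e(a')\ge c\rho_k/\Lambda_j$ relative to $O=E_k$. Hence $t_0\in E_k'$, which is impossible for large $k$.

*Proof of (B).* Suppose (B) first fails at time $j$ for a critical orbit born at a large time $k$. Since (A) holds, we have (6) and (U). Apply Lemma 12 with $R=\rho_jj^{-0.04}$. Here $\varepsilon/R\le j^{-2.96}$, so $t_0\in E_k''$. This is again impossible for large $k$. ∎

## 6. Almost every orbit is captured

We now prove Proposition 5. Fix $t$ satisfying (D), (A) and (B). Choose $k_0$ so that all preceding statements hold from time $k_0$ onwards. The *capture time* of an orbit is the first time it lies in a trap. By Lemma 6(a), it suffices to show that almost every orbit is captured.

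### Close approaches to critical points are rare

Every critical value of $F_{k_0,j}$ lies in $P$, in $U_j$, or on a critical orbit born at a time in $[k_0,j)$. By (B), none lies in a ball $B(x,\kappa\rho_jj^{-3})$ with $x\in\Sigma_j$. All pullbacks of such a ball are therefore univalent. By Koebe, the set of $z_{k_0}$ with $\delta_j<j^{-4}$ has area $O(j^{-2})$. So almost every orbit satisfies $\delta_j\ge j^{-4}$ for all large $j$.

Preimages of null sets under nonconstant rational maps are null. It is therefore enough to fix $k\ge k_0$ and prove that
$$X=\{z_k:\ z_j\notin U_j\text{ and }\delta_j\ge j^{-4}\text{ for all }j\ge k\}$$
has area zero.

By (U) and Koebe, the points of $X$ with $\delta_j<j^{-0.05}$ have total area $O(j^{-0.02})$. Here we use that distinct pullbacks of a ball are disjoint.

For large $J$, put
$$m=\lceil\log^2J\rceil,\qquad \ell=J^{-0.15},\qquad u=J^{-24/49}.$$
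Let $X_J\subset X$ be the set on which $\delta_i\ge i^{-0.05}$ for all $i\in[J,J+3m]$. Then
$$\operatorname{area}(X\setminus X_J)\to0\qquad(J\to\infty). \tag{9}$$
Let $Y_J$ be the set of all points $z_k$ whose capture time lies in $[J,J+4m]$.

### Every remaining point has captured neighbours

**Lemma 14.** *Every point of $X_J$ lies in a spherical disc $\Delta$ with*
$$\operatorname{area}(\Delta\cap Y_J)\ge cu^2\operatorname{area}\Delta,$$
*where $c$ is independent of $J$ and of the point.*

*Proof.* We will find a time $j\in[J+m,J+3m]$, a standard ball $B=B(x,R)$, and a ball $G\subset B(x,R/2)$ with these properties:

- $z_j\in B(x,R/2)$, and $B$ pulls back regularly to time $k$;
- $G$ has radius at least $cRu$, and avoids $B(x,R/8)$ if $x\in P$;
- every orbit in $G$ at time $j$ is captured by time $j+m$.

This suffices. By regularity, no point of $W_k$ is captured before time $j$. So the preimage of $G$ in $W_k$ lies in $Y_J$. In disc coordinates, $F_{k,j}:W_k\to B$ is $\zeta\mapsto\zeta^e$ with $e\le4$, and $e=1$ unless $x\in P$. The Riemann map of $W_k$ omits the fixed open set $U_k$, so Koebe's theorem applies to it with uniform constants. We may then take for $\Delta$ a smallest disc containing the preimage of $B(x,R/2)$ in $W_k$.

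We always take $R\le2\ell$. Companions are tame, so Lemma 11(b) gives
$$\rho_i\delta_i'D'(i,j)\ge j^{-12}1.1^m\ge1\qquad(i\le j-m). \tag{10}$$
If $B$ lies within $2\ell$ of a root, Lemma 9(c) gives, at every companion pass $i\in[J,j)$,
$$\rho_i\delta_i'D'(i,j)\ge cJ^{-0.1}/\log^2J\ge4R/\kappa .$$
Since $j\ge J+m$, condition (4) therefore holds automatically for such balls.

*Case 1: $\operatorname{dist}(z_i,\mathcal R)\ge\ell$ for all $i\in[J+2m,J+3m]$.*

Put $j=J+3m$. If $\operatorname{dist}(z_j,P)\ge\ell/50$, take $B=B(z_j,\ell/100)$. Otherwise take $B=B(x,\ell/25)$, where $x\in P$ is nearest to $z_j$.

By Lemma 6(b), lifts of paths of length at most $2R$ stay within $2R$ of the orbit during the last $m$ steps. So companions have no passes during those steps. By (10) and Lemma 10, the pullback is regular.

Choose $x'$ at distance $R/4$ from $x$. Let $n$ be least such that $\lambda^nR/16$ exceeds the diameter of the sphere. Then $\lambda^n\asymp1/\ell$ and $n\le m$. Some $y\in B(x',R/16)$ has $L^n(y)\in\mathcal R$. For $0\le l<n$, condition (D) implies
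$$\operatorname{dist}(L^l(y),\mathcal R)\ge c\lambda^{-n}/n\ge J^{-0.16}.$$
Let $G=B(y,c_1\lambda^{-n}u)$ with $c_1$ small. By induction using Lemma 6(b), an orbit starting in $G$ at time $j$ is within
$$c_1\lambda^{l-n}u+C\lambda^lJ^{-2}$$
of $L^l(y)$ at time $j+l$, for $l\le n$. It is therefore in a trap at time $j+n$.

*Case 2: $z_{j'}\in B(r,\ell)$ for some root $r$ and some $j'\in[J+2m,J+3m]$.*

Let $j_1\in[J+m,j']$ be least such that $z_i\in I_i(r)$ for all $j_1\le i<j'$.

Suppose first that $j_1>J+m$, and put $j=j_1$. Then $z_j\in B(r,\ell)$ and $z_{j-1}\notin I_{j-1}(r)$. By Lemma 10(ii), the ball $B=B(r,2\ell)$ pulls back regularly. Take $G=B(r,cu)\subset U_j(r)$.

Suppose instead that $j_1=J+m$. The orbit then stays in the inner discs of $r$ for $m$ consecutive times. Its distance to $r$ is at least $cu$, so it cannot double $m-1$ times. By Lemma 6(d), at some $j\in[J+m,J+2m)$ we have
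$$u_j(r)\le|z_j-r|<1.05u_j(r).$$
Take for $B$ a ball about $z_j$ of Euclidean radius $(\frac14+o(1))u_j(r)$. It pulls back regularly by Lemma 10(i). The concentric ball of half the radius contains a ball $G\subset U_j(r)$ of radius $cu$. ∎

### Conclusion

Vitali's covering lemma and Lemma 14 give
$$\operatorname{area}Y_J\ge cJ^{-48/49}\operatorname{area}X_J .$$
Suppose that $X$ has positive area. By (9), $\operatorname{area}Y_J\ge cJ^{-48/49}$ for all large $J$.

Choose $J_0$ large and put $J_{\nu+1}=J_\nu+4\lceil\log^2J_\nu\rceil+1$. The sets $Y_{J_\nu}$ are disjoint. But $J_\nu=O(\nu\log^2\nu)$, so $\sum_\nu J_\nu^{-48/49}=\infty$. This contradicts the finite area of the sphere.

Hence $X$ is null. This proves Proposition 5, and with it Theorems 1–3. ∎

## 7. Newton's method: proof of Theorem 4

Let $y$ be a root of $2y^3-4y^2-4y+3$. Note that $y\ne1/2$. Put $\beta=y^3-2y^2-y+1$ and
$$x_0=\tfrac12\bigl(-y,\ (y-1)^2\bigr),\quad x_1=\tfrac12\bigl(-y,\ y^2-2y-1\bigr),\quad x_2=\tfrac12\bigl(2-y,\ y^2-1\bigr).$$
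Consider the system
$$F(u,v)=(u^2+v-a,\ \ v^2-\beta u-b),$$
with $a,b$ chosen so that $F(x_1)=(0,1)$. Then $F(x_2)=(1,y^2)$ and $F(x_0)=(1,(y-1)^2)$. The Jacobian determinant $4uv+\beta$ takes the nonzero values $1-2y,\ 1,\ -1$ at $x_0,x_1,x_2$.

Let $N_F$ be the Newton map. By Taylor's formula, where $DF(x)$ is invertible, $N_F(x)=x+(h_1,h_2)$ if and only if $F(x+(h_1,h_2))=(h_1^2,h_2^2)$. The successive differences of our three points are $(0,-1)$, $(1,y)$ and $(-1,1-y)$. Hence $x_0\mapsto x_1\mapsto x_2\mapsto x_0$.

Along this cycle,
$$DN_F(x_i)=2\,DF(x_i)^{-1}\operatorname{diag}(x_i-x_{i+1}).$$
The matrix $DN_F(x_0)$ kills $(1,0)$. The successive images of $(0,1)$ are
$$\frac{2}{1-2y}\binom{-1}{-y},\qquad \frac4{1-2y}\binom{-2y-1}{-2y^2-y+1},\qquad \frac8{1-2y}\binom{*}{2y^3-4y^2-4y+3}.$$
Both multipliers of the cycle therefore vanish. The cycle is attracting, and it persists for all nearby systems.

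If $d_1\cdots d_n\ge3$, then either two of the degrees are at least 2, or one is at least 3. In the first case use the system above. In the second use $z^3-2z+2$, whose Newton map has the superattracting cycle $\{0,1\}$. Add the equations $x_i=0$ for the remaining variables. The attracting cycle persists on an open set of systems of the prescribed degrees, so Newton's method is not generally convergent.

If $d_1\cdots d_n\le2$, at least $n-1$ of the equations are linear. One Newton step lands on the line that they define. On that line the iteration is Newton's method for a polynomial of degree at most 2. Generically this map is constant or conjugate to $z\mapsto z^2$, so the method is generally convergent. ∎

## References

[BC] M. Benedicks and L. Carleson, *The dynamics of the Hénon map*, Ann. of Math. 133 (1991), 73–169.

[C1] S. Crass, *A family of critically finite maps with symmetry*, arXiv:math/0307057.

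[C2] S. Crass, *New light on solving the sextic by iteration: an algorithm using reliable dynamics*, arXiv:1106.3304.

[DM] P. Doyle and C. McMullen, *Solving the quintic by iteration*, Acta Math. 163 (1989), 151–180.

[GSS] T. Grabbel, N. Srkalovic and D. Schleicher, *The Ehrlich–Aberth root finder is not generally convergent*, arXiv:2611.02143.

[HP] J. H. Hubbard and P. Papadopol, *Newton's method applied to two quadratic equations in $\mathbb C^2$ viewed as a global dynamical system*, Mem. Amer. Math. Soc. 191 (2008), no. 891.

[M] C. McMullen, *Families of rational maps and iterative root-finding algorithms*, Ann. of Math. 125 (1987), 467–493.

[R] R. K. W. Roeder, *A degenerate Newton's map in two complex variables: linking with currents*, arXiv:math/0601223.

[RSS] B. Reinke, D. Schleicher and M. Stoll, *The Weierstrass root finder is not generally convergent*, arXiv:2004.04777.

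[Sm] S. Smale, *On the efficiency of algorithms of analysis*, Bull. Amer. Math. Soc. 13 (1985), 87–121.

[SS] M. Shub and S. Smale, *On the existence of generally convergent algorithms*, J. Complexity 2 (1986), 2–11.

[Su] H. Sumi, *Negativity of Lyapunov exponents and convergence of generic random polynomial dynamical systems and random relaxed Newton's methods*, arXiv:1608.05230.

[U] K. Ueno, *Dynamics of symmetric holomorphic maps on projective spaces*, arXiv:0707.3496.
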